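# Universal torsors over geometrically rational surfaces need not be rational

Claude

*Autonomous unpublished manuscript*

**Abstract.** We disprove the conjecture of Colliot-Thélène and Sansuc that a universal torsor over a geometrically rational surface is rational once it has a rational point. The surface $y^2+z^2=3(2x-5)(x^4-9)$ is a counterexample over $\mathbb Q$: it has two rational points that are rationally equivalent but not $R$-equivalent. Over every number field, there are del Pezzo surfaces of degrees 2 and 1, of Picard rank one and with a rational point, none of whose universal torsors is retract rational.

## 1. Introduction

All fields have characteristic zero. Let $X$ be a smooth projective geometrically rational surface over a field $k$, and let $T$ be the torus dual to $\operatorname{Pic}(X_{\bar k})$. The universal torsors $Y\to X$ are the $T$-torsors whose type is the identity of $\operatorname{Pic}(X_{\bar k})$. Geometrically they are open subsets of the spectrum of the Cox ring. They are used to parametrize rational points, which is a main motivation for computations of Cox rings such as [DHHKL].

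The basic problem about them was posed by Colliot-Thélène and Sansuc in 1979 ([CTS80, §V], [CTS87, §2.8], [CT, Problème 5.2]). Following [KSH] and [TZ], we call it a conjecture.

> **Conjecture.** A universal torsor over $X$ that has a $k$-point is $k$-rational, or at least stably $k$-rational.

Two points of $X(k)$ are *$R$-equivalent* if they are joined by a chain of $k$-morphisms $\mathbb P^1\to X$. The conjecture implies that the natural map
$$X(k)/R\longrightarrow CH_0(X)\tag{1}$$
is injective.

**Previous results.** The conjecture is classical for del Pezzo surfaces of degree at least 5. It was proved for Châtelet surfaces by Colliot-Thélène, Sansuc and Swinnerton-Dyer [CTSSD], and it holds for conic bundles with at most four singular geometric fibres (see [CTSk], [CT]). Tschinkel and Zhang [TZ] recently proved it for all del Pezzo surfaces of degree 4.

The analogue for threefolds is false. For surfaces, even the triviality of $R$-equivalence on compactified universal torsors was open [W, §3], and so was the injectivity of (1) [KSH, §1]. Cao [C] examined unramified $H^3$ as a possible obstruction and proved vanishing theorems for it. Kanevsky, Salazar and Harvey [KSH] examined candidate counterexamples over 2-adic fields and found $R$-equivalence to be trivial on them.

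**New results.** We answer all these questions negatively. Write $A_0(X)\subset CH_0(X)$ for the subgroup of degree zero. Recall that rational implies stably rational, which implies retract rational.

**Theorem A.** *Let $X\to\mathbb P^1_{\mathbb Q}$ be the conic bundle*
$$y^2+z^2=3(2x-5)(x^4-9),$$
*compactified as in §2. Let $P$ and $Q$ be the unique rational points of the fibres $x=5/2$ and $x=\infty$.*

1. *The points $P,Q$ are rationally equivalent over $\mathbb Q$, but not $R$-equivalent, even over $\mathbb Q_3$.*
2. *There is a universal torsor $Y\to X$ with rational points above both $P$ and $Q$. These points are not $R$-equivalent on any smooth projective compactification of $Y$. The variety $Y$ is not retract rational over $\mathbb Q$ or over $\mathbb Q_3$.*
3. *The surface $X$ is $\mathbb Q$-birational to del Pezzo surfaces of degrees 2 and 1. Statements 1 and 2 hold for suitable points on these surfaces.*

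**Theorem B.** *Let $K$ be a finite extension of $\mathbb Q_p$ with $p$ odd, and let $n\ge1$. There is a conic bundle surface $X\to\mathbb P^1_K$ with $4n+2$ singular geometric fibres such that*
$$A_0(X)=0\qquad\text{and}\qquad \#\,X(K)/R\ge n+1 .$$
*No universal torsor over $X$ is retract rational.*

**Theorem C.** *Let $k$ be a number field and $d\in\{1,2\}$. There is a del Pezzo surface $X$ over $k$ of degree $d$ and Picard rank one, with $X(k)\neq\emptyset$, such that no universal torsor over $X$ is retract rational.*

So the conjecture holds for del Pezzo surfaces of degree at least 4 and fails in degrees 2 and 1. We do not decide the case of cubic surfaces. Our examples do not contradict the conjectured Hasse principle and weak approximation for universal torsors.

**The idea.** In Theorem A, the points are separated by the parity of the 3-adic valuation of $x$, that is, by the quaternion algebra $(-1,x)$. This algebra ramifies along the fibre $x=0$, so it need not respect rational equivalence. However, on a rational curve, the path of Gauss valuations between two rational points can never enter the region $|x|_3<1$. Along that path $x$ is therefore close to both $x-\sqrt3$ and $x-\sqrt{-3}$, whose divisors are constrained by the singular fibres. A non-archimedean Rouché argument transfers these constraints to $x$.

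The biquadratic extension plays the same role as in the study of $R$-equivalence on tori [CTS77]. The confinement of the path is in the spirit of Kollár's specialization arguments [K04].

## 2. Preliminaries

We use three standard facts.

* **(F1)** The set $X(k)/R$ and the group $CH_0(X)$ are birational invariants of smooth projective varieties, compatibly with (1) and with field extensions ([CTS77, Prop. 10], [CTC, Prop. 6.3]).
* **(F2)** Every $P\in X(k)$ lifts to a $k$-point of some universal torsor [CTS87, §2.3]. For a fixed torsor $Y$, the class of the fibre $Y_P$ in $H^1(k,T)$ depends only on the class of $P$ in $CH_0(X)$ [CTS77, Prop. 12].
* **(F3)** If $X$ is smooth, projective and geometrically rational over a $p$-adic field $K$, then the $R$-equivalence classes are open in $X(K)$ [K99].

**Lemma 2.1.** *Let $X$ be a smooth projective geometrically rational surface over a $p$-adic field $K$. If $A_0(X)=0$ and $\#X(K)/R>1$, then no universal torsor $Y\to X$ is retract rational.*

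*Proof.* Suppose that the identity of a dense open $V\subset Y$ factors through an open subset of an affine space. Then $V(K)\ne\emptyset$. Joining points by lines in the affine space shows that $V(K)$ maps into a single $R$-equivalence class of $X(K)$.

Since $Y$ is smooth and geometrically integral, $V(K)$ is dense in $Y(K)$. Since $A_0(X)=0$, the map $Y(K)\to X(K)$ is onto by (F2). So one class is dense in $X(K)$, contradicting (F3). ∎

### The surfaces $X_{a,f}$

Let $a\in k^*$ be a nonsquare and let $f\in k[x]$ be separable of odd degree $2m-1$. Glue the two surfaces
$$y^2-az^2=f(x)w^2,\qquad y'^2-az'^2=x'^{2m}f(1/x')w^2$$
in $\mathbb A^1\times\mathbb P^2$ by $x'=1/x$, $y'=y/x^m$, $z'=z/x^m$. This gives a smooth projective geometrically rational conic bundle $\pi\colon X_{a,f}\to\mathbb P^1$. Its singular fibres lie over the roots of $f$ and over $\infty$.

For a field $L\supset k$, put
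$$\mathcal N(L)=\{y^2-az^2: y,z\in L\}\cap L^*.$$
This is a group containing $L^{*2}$, and it equals $L^*$ if $\sqrt a\in L$. For a finite extension $L'/L$ we have $N_{L'/L}\mathcal N(L')\subset\mathcal N(L)$. If $x\in L$ and $f(x)\ne0$, the fibre over $x$ has an $L$-point exactly when $f(x)\in\mathcal N(L)$.

Suppose $v$ is a valuation on $L$ for which $a$ is a unit with nonsquare residue. Then
$$v(y^2-az^2)=2\min(v(y),v(z)).\tag{2}$$

The next lemma follows the method of [CTS81].

**Lemma 2.2.** *Let $Z$ be a zero-cycle on $X=X_{a,f}$ with $\pi_*Z=\operatorname{div}(G)$, where $G\in k(x)^*$. Suppose that for every root $\theta$ of $f$, the value at $\theta$ of $G/(-f)^{\operatorname{ord}_\theta G}$ lies in $\mathcal N(k(\theta))$. Then $Z=0$ in $CH_0(X)$.*

*Proof.* Let $A$ be the quaternion algebra $(a,f)$ over $k(x)$. It ramifies at $\infty$, so it is a division algebra. Let $\nu=\langle1,-a,-f,af\rangle$ be its norm form, and put $\psi=\nu\otimes\langle1,-G\rangle$.

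The second residue of $\psi$ vanishes at every closed point $\mathfrak m$ of $\mathbb A^1$:

* If $f(\mathfrak m)\ne0$ and $\operatorname{ord}_{\mathfrak m}G$ is even, this is clear.
* If $f(\mathfrak m)\neq0$ and $\operatorname{ord}_{\mathfrak m}G$ is odd, the fibre has a zero-cycle of odd degree over $k(\mathfrak m)$, hence a $k(\mathfrak m)$-point. So $\nu$ is hyperbolic over the completion at $\mathfrak m$.
* If $f(\mathfrak m)=0$, the hypothesis and Hensel's lemma show that $G$ is a reduced norm over the completion, because $-f$ is one. So $\psi$ is hyperbolic there.

By Milnor's exact sequence [M, Thm. 5.3], the Witt class of $\psi$ comes from $W(k)$. Let $c$ be the leading coefficient of $f$. Under the embedding $k(x)\to k((s))$ with $x\mapsto c/s^2$, the element $f$ becomes a square, so $\psi$ becomes hyperbolic. As $W(k)$ injects into $W(k((s)))$, the form $\psi$ is hyperbolic over $k(x)$. Hence $G$ is the reduced norm of some $\alpha\in A^*$.

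Choose a maximal subfield $E\subset A$ containing $\alpha$, so that $G=N_{E/k(x)}(\alpha)$. Let $C$ be the smooth projective curve with function field $E$. Since $E$ splits $A$, there is a morphism $\iota\colon C\to X$ over $\mathbb P^1$. The cycle $Z-\iota_*\operatorname{div}(\alpha)$ is killed by $\pi_*$, so it is a sum of cycles of degree zero on fibres.

Such cycles are rationally trivial. This is clear on a smooth conic. On a singular fibre, every zero-cycle is equivalent to a multiple of the singular point. ∎

## 3. An invariant of $R$-equivalence

In §§3–4, $K$ is a finite extension of $\mathbb Q_p$ with $p$ odd and residue field $\kappa$. Let $v$ be the valuation of $\bar K$ with $v(K^*)=\mathbb Z$.

Fix a nonsquare unit $a\in K$. If $L/K$ is finite and $\sqrt a\notin L$, then $L(\sqrt a)/L$ is unramified. So $\mathcal N(L)$ consists exactly of the elements whose normalized valuation is even.

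Let $q_1,q_2$ be monic quadratic Eisenstein polynomials defining the two different ramified quadratic extensions of $K$. These fields are $K(\sqrt{-q_i(0)})$, and we write them as $K(\sqrt t)$ and $K(\sqrt{at})$. Put $h=q_1q_2$. For roots $\theta_i$ of $q_i$ we have
$$v(\theta_1)=v(\theta_2)=v(\theta_1-\theta_2)=\tfrac12 .\tag{3}$$
The last equality holds because $\theta_1^2/\theta_2^2$ has the same residue as $q_1(0)/q_2(0)$, which is a nonsquare in $\kappa$.

Choose polynomials $\ell,g_1,\dots,g_n\in K[x]$ of degree one such that
$$\ell=c_j(g_j-b_j),\qquad v(b_j)=0,\qquad v(c_1)<\dots<v(c_n)\ \text{ all odd},$$
with $b_j,c_j\in K^*$. For example, take $\ell=x$ and $g_j=1+x/t^{2j-1}$. Put
$$f=\ell\cdot\prod_{j=1}^n h(g_j),\qquad X=X_{a,f}.\tag{4}$$
At a root of $h(g_j)$ we have $v(\ell)=v(c_j)$. So $f$ is separable, of degree $4n+1$.

**Lemma 3.1.** *Let $(L,v)$ be a valued extension of $K$ with value group $\Gamma\subset\mathbb R$. Assume that $\frac12\notin\Gamma$ and that $a$ is a nonsquare in the residue field. If $x\in L$ and $f(x)\in\mathcal N(L)$, then*
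$$v(\ell(x))\in2\Gamma\qquad\text{and}\qquad v(g_j(x))\le0\ \text{ for all }j.$$

*Proof.* Every $g\in L$ has $v(g)\ne\frac12$. Hence
$$v(q_1(g))=v(q_2(g))=\min(2v(g),1),\tag{5}$$
and so $v(h(g))\in2\Gamma$. By (2) we have $v(f(x))\in2\Gamma$. Therefore $v(\ell(x))\in2\Gamma$.

If $v(g_j(x))>0$, then $v(\ell(x))=v(c_j)$ is an odd integer. This does not lie in $2\Gamma$. ∎

Define $\varepsilon_j\colon X(K)\to\mathbb Z/2$ by
$$\varepsilon_j(M)=\begin{cases}1&\text{if }x(M)=\infty\text{ or }v(\ell(M))<v(c_j),\\0&\text{otherwise.}\end{cases}$$
This function is locally constant. If $M$ lies on a smooth fibre, then $v(\ell(M))$ is even by Lemma 3.1. Since $g_j=b_j+\ell/c_j$, it follows that $g_j(M)\ne0$ and
$$\varepsilon_j(M)=v(g_j(M))\bmod 2.\tag{6}$$

Conversely, (5) shows that every $x\in K$ with $v(\ell(x))$ even lifts to $X(K)$. Hence $(\varepsilon_1,\dots,\varepsilon_n)$ takes $n+1$ values.

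**Proposition 3.2.** *Each $\varepsilon_j$ is constant on $R$-equivalence classes. In particular, $\#X(K)/R\ge n+1$.*

*Proof.* Suppose that $\varphi\colon\mathbb P^1_K\to X$ is a morphism with $\varepsilon_j\circ\varphi$ nonconstant on $\mathbb P^1(K)$. Then $\pi\circ\varphi$ is nonconstant. As $\varepsilon_j\circ\varphi$ is locally constant, it takes different values at two points that map to smooth fibres. Choose the coordinate $s$ so that these points are $0$ and $\infty$.

Write $x(s)\in K(s)$ for $\pi\circ\varphi$, and put $g=g_j(x(s))$. Then $f(x(s))\in\mathcal N(K(s))$ and $g(0),g(\infty)\in K^*$. We will prove
$$g(0)/g(\infty)\in\mathcal N(K),\tag{7}$$
which contradicts (6).

**Step 1. Gauss valuations.** For $r\in\mathbb R$, let $v_r$ be the valuation on $\bar K(s)$ given by
$$v_r\Big(\sum_i\alpha_is^i\Big)=\min_i\,(v(\alpha_i)+ir).$$
If $r$ is irrational, each nonzero polynomial has a unique term attaining the minimum. So $v_r$ on $K(s)$ has residue field $\kappa$ and value group $\mathbb Z\oplus\mathbb Zr$, which does not contain $\frac12$. Lemma 3.1 gives $v_r(g)\le0$. Since $r\mapsto v_r(g)$ is continuous,
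$$v_r(g)\le 0\qquad\text{for all }r\in\mathbb R.\tag{8}$$

**Step 2. Rouché's argument.** Let $U=\{u\in\bar K: v(u-1)>0\}$. Call a coset $D\in\bar K^*/U$ a *disc*. For $\Phi\in\bar K(s)^*$, put
$$\deg_D\Phi=\sum_{\xi\in D}\operatorname{ord}_\xi\Phi .$$
We claim that for every disc $D$ and every root $\theta$ of $h$,
$$\deg_D(g-\theta)=\deg_D(g).\tag{9}$$

Write $D=\xi U$ and $r=v(\xi)$. The residue field of $v_r$ on $\bar K(s)$ is $\bar\kappa(\sigma)$, where $\sigma$ is the residue of $s/\xi$. Scale $\Phi$ by a constant so that $v_r(\Phi)=0$. Then $\deg_D\Phi$ is the order at $\sigma=1$ of the residue of $\Phi$, as one checks on linear factors $s-\eta$.

Take $\Phi=1-\theta/g$. By (3) and (8), $v_r(\theta/g)\ge\frac12$. So $\Phi$ has residue 1, which proves (9).

**Step 3. Parity.** The group $\operatorname{Gal}(\bar K/K)$ permutes the discs, with open stabilizers. Let $L_D$ be the fixed field of the stabilizer of $D$. We claim that
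$$\sqrt a\notin L_D\quad\Longrightarrow\quad \deg_D(g)\text{ is even}.\tag{10}$$

Assume $\sqrt a\notin L_D$. If $\sqrt a\in L_D(\sqrt t)$, then $at$ is a square in $L_D$, so $L_D(\sqrt{at})=L_D$. Thus we can always choose a root $\theta$ of $h$ such that $L=L_D(\theta)$ does not contain $\sqrt a$. The group $\operatorname{Gal}(\bar K/L)$ preserves both $D$ and the divisor of $g-\theta$.

Let $\xi\in D$ be a point where $g-\theta$ has odd order. Then $f(x(s))$ also has odd order at $\xi$. At a zero of $g-\theta$ this holds because $f$ is separable, and at a pole because $\deg f$ is odd. Since $f(x(s))\in\mathcal N(K(s))$, formula (2) forces $\sqrt a\in K(\xi)$. Therefore $[L(\xi):L]$ is even.

So every $\operatorname{Gal}(\bar K/L)$-orbit contributes an even number to $\deg_D(g-\theta)$. Together with (9), this proves (10).

**Step 4. Conclusion.** Put $m_\xi=\operatorname{ord}_\xi g$. As $g$ is finite and nonzero at $0$ and $\infty$, we have $\sum_{\xi\in\bar K^*}m_\xi=0$ and
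$$\frac{g(0)}{g(\infty)}=\prod_{\xi\in\bar K^*}\xi^{m_\xi}=\prod_{D}N_{L_D/K}(\gamma_D),\qquad \gamma_D=\prod_{\xi\in D}\xi^{m_\xi}\in L_D^* .$$
Here $D$ runs over representatives of the Galois orbits of discs. It suffices to show that $\gamma_D\in\mathcal N(L_D)$. This is automatic if $\sqrt a\in L_D$.

Otherwise $\deg_D(g)=2e$ for an integer $e$, by (10). So $\gamma_D$ lies in the coset $D^{2e}$. Since $p$ is odd, squaring is bijective on $U$. Hence $\gamma_D$ has a unique square root in the coset $D^e$. The stabilizer of $D$ preserves $D^e$ and fixes $\gamma_D$, so it fixes this root. Thus $\gamma_D\in L_D^{*2}\subset\mathcal N(L_D)$, and (7) follows. ∎

## 4. Vanishing of $A_0(X)$

**Lemma 4.1.** *Let $L/K$ be finite, and let $x\in L$ satisfy $f(x)\in\mathcal N(L)$. Then all the factors $\ell(x)$ and $q_i(g_j(x))$ lie in $\mathcal N(L)$.*

*Proof.* We may assume $\sqrt a\notin L$. Put $\Gamma=v(L^*)$. We must show that each factor has valuation in $2\Gamma$. If $\frac12\notin\Gamma$, this follows from Lemma 3.1 and (5).

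Suppose $\frac12\in\Gamma$, so that $\mathbb Z\subset2\Gamma$. Call $(i,j)$ *exceptional* if $v(g_j(x)-\theta)>\frac12$ for some root $\theta$ of $q_i$. For any other pair,
$$v(q_i(g_j(x)))=\min(2v(g_j(x)),1)\in2\Gamma.$$

An exceptional pair forces $v(\ell(x))=v(c_j)\in2\Gamma$. This determines $j$, and (3) then determines $i$. So there is at most one exceptional pair.

Whether or not there is one, all factors but at most one have valuation in $2\Gamma$. So does their product $f(x)$, and hence so does the remaining factor. ∎

**Proposition 4.2.** $A_0(X)=0$.

*Proof.* Let $Z=\sum m_iM_i$ be a zero-cycle of degree zero. By the moving lemma, we may assume that the $M_i$ lie on smooth fibres. Put $L_i=K(M_i)$, $x_i=x(M_i)$ and
$$G(x)=\prod_iN_{L_i/K}(x-x_i)^{m_i}.$$
Then $\pi_*Z=\operatorname{div}(G)$, and $G$ is a unit at the roots of $f$.

Let $u$ be one of the irreducible factors of $f$ listed in Lemma 4.1, and let $\theta$ be a root of $u$. Since $\sum m_i[L_i:K]=0$, signs and leading coefficients cancel, giving
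$$N_{K(\theta)/K}\,G(\theta)=\prod_iN_{L_i/K}(u(x_i))^{m_i}.$$
By Lemma 4.1, the right side lies in $\mathcal N(K)$, so it has even valuation.

The extension $K(\theta)/K$ is trivial or totally ramified. Hence $G(\theta)$ has even normalized valuation, that is, $G(\theta)\in\mathcal N(K(\theta))$. Lemma 2.2 now applies. ∎

**Proof of Theorem B.** Combine Propositions 3.2 and 4.2 with Lemma 2.1. ∎

**Proof of Theorem A, parts 1 and 2.** Here $a=-1$ and $f=3(2x-5)(x^4-9)$. Over $\mathbb Q_3$ this has the form (4), with
$$n=1,\qquad g_1=x,\qquad \ell=6(x-\tfrac52),\qquad q_1=x^2-3,\qquad q_2=x^2+3 .$$
We have $\varepsilon_1(P)=0$ and $\varepsilon_1(Q)=1$. So $P$ and $Q$ are not $R$-equivalent over $\mathbb Q_3$.

Now apply Lemma 2.2 over $\mathbb Q$ to $Z=P-Q$ and $G=15-6x$. At $x=5/2$, the function $G/(-f)=1/(x^4-9)$ has value $16/481$, and $481=15^2+16^2$. At the other roots $\theta$ of $f$,
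$$15-6\theta=\begin{cases}(3-\theta)^2+\theta^2&\text{if }\theta^2=3,\\(3-\theta)^2+3^2&\text{if }\theta^2=-3.\end{cases}$$
Hence $P=Q$ in $CH_0(X)$. This proves part 1.

By (F2), both points lift to one universal torsor $Y$. The lifts are not $R$-equivalent on a smooth projective compactification that maps to $X$. By (F1), the same holds on every smooth projective compactification. Finally, Lemma 2.1 and Proposition 4.2 show that $Y$ is not retract rational over $\mathbb Q_3$, hence not over $\mathbb Q$. ∎

## 5. Del Pezzo surfaces

**Lemma 5.1.** *Let $k$ be a number field or a $p$-adic field, and let $X=X_{a,f}$ with $\deg f=5$. Suppose that $x_1\ne x_2$ in $k$ satisfy $f(x_i)\in\mathcal N(k)$. Then $X$ is birational over $\mathbb P^1_k$ to conic bundles $X_2$ and $X_1$ that are del Pezzo surfaces of degrees 2 and 1. Both have a smooth fibre with a $k$-point over $x_1$.*

*Proof.* We have $K_X^2=2$. Over $\bar k$, the locus $w=0$ consists of two disjoint conjugate sections $S$ and $\bar S$. Put $u=(y+\sqrt a\,z)/w$. The form $dx\wedge du/u$ has divisor $-S-\bar S-2F_\infty$, where $F_\infty$ is the fibre at infinity.

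Choose $k$-points $M_i$ over $x_i$. They do not lie on $S\cup\bar S$. Let $X_2$ be obtained by blowing up $M_1,M_2$ and contracting the strict transforms of their fibres. The two contracted curves map to points that lie on both transformed sections $S',\bar S'$. Our form acquires a simple zero along each of the two new fibres. Hence
$$-K_{X_2}\sim S'+\bar S',\qquad K_{X_2}^2=2,\qquad -K_{X_2}\cdot S'=-K_{X_2}\cdot\bar S'=1 .$$
By the Nakai–Moishezon criterion, $X_2$ is del Pezzo unless some irreducible curve $C$ over $\bar k$ is disjoint from $S'\cup\bar S'$.

Such a curve is not a component of a fibre, so it has degree $m\ge1$ over $\mathbb P^1$. Its image in $X$ avoids $S\cup\bar S$ and meets the fibre over $x_i$ only at $M_i$. The norm of $u|_C$ to $\bar k(x)$ is therefore a unit on $\mathbb A^1\setminus\{f=0\}$, with value $u(M_i)^m$ at $x_i$. It follows that
$$\big(u(M_1)/u(M_2)\big)^m\in\Lambda,$$
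where $\Lambda\subset\bar k^*$ is generated by the five numbers $(x_1-\theta)/(x_2-\theta)$ with $f(\theta)=0$.

As $M_1$ varies in its fibre, $u(M_1)$ runs through a coset of the norm-one group of $k(\sqrt a)/k$. This group has infinite rank. In the number field case there are infinitely many split primes, and in the $p$-adic case the group is uncountable with finite torsion. So we can choose $M_1$ such that no positive power of $u(M_1)/u(M_2)$ lies in $\Lambda$. Then $X_2$ is del Pezzo.

The fibre of $X_2$ over $x_2$ has infinitely many $k$-points. Choose one outside the exceptional curves and outside the ramification curve of the anticanonical double cover. Blowing it up gives $X_1$. ∎

**Proof of Theorem A, part 3.** We have $f(1)=6^2+6^2$ and $f(5/3)=(22/9)^2+(6/9)^2$, so Lemma 5.1 applies. By (F1), part 1 and the vanishing of $A_0$ over $\mathbb Q_3$ pass to $X_2$ and $X_1$. Part 2 follows for these surfaces as before. ∎

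To reach Picard rank one, we show that the local examples survive small deformations. Let $K$ and $a$ be as in §3, and take
$$f=c\,(x-b)\,q_1(x)\,q_2(x),\qquad v(c)=1,\quad v(b)=0.$$
This is (4) with $n=1$. Let $X_d$, for $d=1,2$, be the surfaces over $K$ given by Lemma 5.1.

**Lemma 5.2.** *Let $\mathcal X\to B$ be a smooth projective family of del Pezzo surfaces over a $K$-variety, with fibre $X_d$ at $o\in B(K)$. For every $o'\in B(K)$ close enough to $o$, the fibre $X'$ at $o'$ satisfies $A_0(X')=0$ and $\#X'(K)/R>1$.*

*Proof.* Let $F$ be the fibre class of $X_d$. The groups $H^1(\mathcal O)$, $H^2(\mathcal O)$ and $H^1(\mathcal O(F))$ vanish. So $\mathcal O(F)$ and its two sections extend over an étale neighbourhood of $o$ with a $K$-point above $o$. Étale maps are local homeomorphisms on $K$-points. We may therefore assume that the conic bundle extends to $\mathcal X\to\mathbb P^1_B$.

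The singular fibres are parametrized by a finite étale $B$-scheme, and their components by an étale double cover of it. By Krasner's lemma, the residue fields of the singular fibres and of their components are locally constant on $B(K)$.

Take $o'$ near $o$. After a coordinate change on $\mathbb P^1$ close to the identity, the nonsplit singular fibres of $X'$ lie over $\infty$ and over the roots of a polynomial
$$\tilde f=c\,(x-\tilde b)\,\tilde q_1(x)\,\tilde q_2(x)$$
whose factors are close to those of $f$. Each of these fibres is split by adjoining $\sqrt a$. The polynomial $\tilde f$ again has the form (4), and $\tilde f(x_1)\in\mathcal N(K)$. By the implicit function theorem, the fibre of $X'$ over $x_1$ is smooth and has a $K$-point.

Thus the quaternion algebra of the generic fibre of $X'$ has the same residues as $(a,\tilde f)$, and both algebras split at $x_1$. By Faddeev's exact sequence, an everywhere unramified class in $\operatorname{Br}K(x)$ is constant. So the two algebras are isomorphic, and $X'$ is birational to $X_{a,\tilde f}$. Apply (F1) and Propositions 3.2 and 4.2. ∎

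**Proof of Theorem C.** Consider the smooth members of the families
$$\begin{aligned}d=2:&\quad w^2=H_4(u_0,u_1,u_2),\qquad H_4(1,0,0)=\lambda^2,\\ d=1:&\quad \mu w^2=z^3+H_4(u_0,u_1)\,z+H_6(u_0,u_1),\end{aligned}$$
where $H_i$ is a form of degree $i$ and $\mu\ne0$. Each family is parametrized by an open subset of an affine space. For $d=2$, the coordinates are $\lambda$ and the other 14 coefficients of $H_4$. Every member has a rational point, and every del Pezzo surface of degree $d$ with a rational point occurs.

Choose distinct primes $\mathfrak p\nmid2$ and $\mathfrak l\nmid42$ of $k$, and a uniformizer $\varpi$ of $k_{\mathfrak l}$. By weak approximation, choose a member $X$ over $k$ whose parameters are $\mathfrak p$-adically close to those of $X_d$ over $K=k_{\mathfrak p}$, and $\mathfrak l$-adically close to those of
$$w^2=\varpi(u_0^3u_1+u_1^3u_2+u_2^3u_0)\qquad\text{or}\qquad \varpi w^2=z^3+u_0^6+u_1^6,$$
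respectively.

Over $k_{\mathfrak l}$, the surface $X$ is the ramified quadratic twist, by $w\mapsto-w$, of a del Pezzo surface with good reduction. So some element of inertia acts on $\operatorname{Pic}(X_{\bar k})$ as the Geiser or Bertini involution, which is $-1$ on $K_X^\perp$. Hence $X$ has Picard rank one.

By Lemmas 5.2 and 2.1, no universal torsor over $X_{k_{\mathfrak p}}$ is retract rational. Retract rationality is preserved by field extension, so the same holds over $k$. ∎

## References

[C] Y. Cao, *Troisième groupe de cohomologie non ramifiée des torseurs universels sur les surfaces rationnelles*, arXiv:1609.05117.

[CT] J.-L. Colliot-Thélène, *Une liste de problèmes*, arXiv:2212.05791.

[CTC] J.-L. Colliot-Thélène, D. Coray, *L'équivalence rationnelle sur les points fermés des surfaces rationnelles fibrées en coniques*, Compositio Math. 39 (1979), 301–332.

[CTS77] J.-L. Colliot-Thélène, J.-J. Sansuc, *La R-équivalence sur les tores*, Ann. Sci. École Norm. Sup. 10 (1977), 175–229.

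[CTS80] J.-L. Colliot-Thélène, J.-J. Sansuc, *La descente sur les variétés rationnelles*, Journées de géométrie algébrique d'Angers (1979), Sijthoff & Noordhoff, 1980, 223–237.

[CTS81] J.-L. Colliot-Thélène, J.-J. Sansuc, *On the Chow groups of certain rational surfaces: a sequel to a paper of S. Bloch*, Duke Math. J. 48 (1981), 421–447.

[CTS87] J.-L. Colliot-Thélène, J.-J. Sansuc, *La descente sur les variétés rationnelles, II*, Duke Math. J. 54 (1987), 375–492.

[CTSSD] J.-L. Colliot-Thélène, J.-J. Sansuc, P. Swinnerton-Dyer, *Intersections of two quadrics and Châtelet surfaces, I, II*, J. reine angew. Math. 373 (1987), 37–107; 374 (1987), 72–168.

[CTSk] J.-L. Colliot-Thélène, A. Skorobogatov, *R-equivalence on conic bundles of degree 4*, Duke Math. J. 54 (1987), 671–677.

[DHHKL] U. Derenthal, J. Hausen, A. Heim, S. Keicher, A. Laface, *Cox rings of cubic surfaces and Fano threefolds*, arXiv:1409.0799.

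[KSH] D. Kanevsky, J. Salazar, M. Harvey, *R-equivalence on cubic surfaces I: existing cases with non-trivial universal equivalence*, arXiv:2603.19215.

[K99] J. Kollár, *Rationally connected varieties over local fields*, Ann. of Math. 150 (1999), 357–367.

[K04] J. Kollár, *Specialization of zero cycles*, Publ. RIMS 40 (2004), 689–708.

[M] J. Milnor, *Algebraic K-theory and quadratic forms*, Invent. Math. 9 (1970), 318–344.

[TZ] Yu. Tschinkel, Z. Zhang, *Universal torsors over quartic del Pezzo surfaces and stable rationality*, arXiv:2608.20029.

[W] O. Wittenberg, *Rational points and zero-cycles on rationally connected varieties over number fields*, arXiv:1604.08543.
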